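\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\def\RR{{\mathbf R}}
\def\SS{{\mathbf S}}
\def\HP{{\mathbf{HP}}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\e}{{\mathrm e}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cR}{{\mathcal R}}

\title{A non-flat Ricci shrinker on $\RR^8$ as a high dimensional limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Singularities of Ricci flow are usually tied to topology, and under various extra hypotheses the gaussian is known to be the only shrinking soliton on Euclidean space. We show that this fails in general: $\RR^8$ carries a complete, non-flat, asymptotically conical gradient shrinker. It is a limit of Einstein metrics whose dimensions go to infinity, and the limit is controlled by a deficit function whose equation is uniform in the dimension. We also show that its asymptotic cone is the cone of an expander on the punctured quaternionic projective plane. Thus, a Ricci flow on Euclidean space can pass through a singularity and come out with homology.
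\end{abstract}

\maketitle

\section{Introduction}

Singularities of Ricci flow usually come with a change in topology. A neck pinches and a connected sum comes apart, or a complex submanifold is blown down. The basic singularity models are the gradient shrinking solitons, or {\it shrinkers}. These are complete manifolds $(M,g)$ with a function $f$ so that
\begin{align}
\Ric+\Hess_f=g\,.
\end{align}
{\it Expanders} satisfy the same equation with $-g$ on the right. Flat $\RR^n$ with a quadratic $f$ is the gaussian shrinker, and it models the regular points of a flow. The familiar non-flat noncompact examples all have nontrivial homology. These include the cylinders, the K\"ahler shrinkers of \cite{FIK,DW,BCCD} and the doubly warped products of \cite{AK}. This leads to a basic question:
\vskip1mm
\begin{quote}
Is the gaussian the only shrinker that is diffeomorphic to Euclidean space?
\end{quote}
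\vskip1mm
The answer is yes in dimensions at most three (see \cite{CCZ}), for rotationally symmetric metrics, \cite{K}, and for K\"ahler shrinkers on ${\mathbf C}^n$ with bounded Ricci curvature, \cite{CDS}. The analogous statement for mean curvature flow in $\RR^3$ is a theorem of Brendle, \cite{Br}. On neighboring questions, Buttsworth and Wood, \cite{BW}, recently found a compact irreducible shrinker that is neither Einstein nor K\"ahler, and Cui, \cite{Cu}, found topologically trivial area-minimizing hypercones. To our knowledge, the question above has remained open in every dimension $n\geq4$. We will show that the answer is no for $n\geq 8$.

Split the unit round metric on $\SS^7$ as $g_1+g_2$, where $g_1$ is the part along the fibers of the Hopf map $\SS^7\to\SS^4$. For $b,c>0$, set $g_{b,c}=b^2g_1+c^2g_2$ and let $C_{b,c}$ be the cone $dr^2+r^2g_{b,c}$. A metric $g$ is {\it asymptotic to} $C_{b,c}$ if $\epsilon^2g$ converges to this cone as $\epsilon\to0$, in the pointed Gromov--Hausdorff sense and smoothly away from the vertex.

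\begin{Thm}\label{t:main}
There is a complete, non-flat, $Sp(2)Sp(1)$-invariant gradient shrinker on $\RR^8$. It is asymptotic to a cone $C_{b,c}$ with $5\,b^2<c^2$ and nonnegative scalar curvature.
\end{Thm}

Products with the gaussian give non-flat shrinkers on $\RR^n$ for every $n\geq8$. The dimensions $4\leq n\leq7$ are not settled here. Since the shrinker is asymptotically conical, it models a singularity of Ricci flow on a closed manifold by a theorem of Stolarski, \cite{S}.

\subsection{Deficit functions and the elliptic limit}

Colding and Minicozzi, \cite{CM}, obtained parabolic results from elliptic ones by adding $N$ dimensions and letting $N\to\infty$; cf.\ \cite{P,BR}. They work pointwise with a {\it deficit function}, the suitably scaled defect in the sharp gradient estimate of \cite{C}, and show that its equation survives in the limit. We will use this idea to prove existence.

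The elliptic problem here is to find a metric $g$ and a function $a>0$ on an $8$-manifold so that $g+a^2g_{\SS^N}$ is Einstein with constant one. If $a^N$ is proportional to $\e^{-f}$, then this turns into the shrinker equation as $N\to\infty$; see \cite{Ca}. On the round sphere we have $|\nabla a|^2+\frac{a^2}{N+7}=1$, so we define the deficit by
\begin{align}\label{e:defD}
D_N=\frac{N\,(N-1)}{a^2}\,\left(|\nabla a|^2+\frac{a^2}{N+7}-1\right)\,.
\end{align}
On a closed base, the inequality $D_N\leq0$ is equivalent to the scalar curvature estimate of Case, Shu and Wei, \cite{CSW}. We will instead impose it as a barrier.

\begin{Thm}\label{t:limit}
Along a sequence $N\to\infty$, there are balls $B_N$ exhausting $\RR^8$ and Einstein metrics $g_N+a_N^2\,g_{\SS^N}$ on $B_N\times\SS^N$ with $D_N<0$ so that, smoothly on compact sets,
\begin{align}
g_N\to g\,,\qquad -N\,\log\frac{a_N}{a_N(0)}\to f-f(0)\,,\qquad D_N\to-R\,.
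\end{align}
Here $(\RR^8,g,f)$ is the shrinker in Theorem \ref{t:main} and $R$ is its scalar curvature.
\end{Thm}

The metrics $g_N$ are found by shooting from the origin with two parameters. A solution can leave a certain region through three walls, one of which is $D_N=0$, and a topological argument shows that some solution never leaves. The main point is to keep the parameters in a compact set that does not depend on $N$. If they degenerate, then the equation for the deficit forces the limit to be one of two explicit solutions. The first is round and is ruled out by a monotone quantity. The second is built from Jensen's Einstein metric on $\SS^7$, \cite{J}. It is ruled out by an instability that comes down to $\frac{80}{9}>8$ for every $N$.

Shooting near a Ricci-flat cone goes back to B\"ohm, \cite{Bo}; see also \cite{NW} and, for shrinkers, \cite{AK}. The closest earlier work is that of Chi, who studied the Ricci-flat metric on $\RR^8$ asymptotic to Jensen's cone, \cite{Ch1}, and used the linearization at that cone to find an Einstein metric on $\SS^8$, \cite{Ch2}. A similar threshold appears for the harmonic map flow in \cite{BiW}.

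\subsection{Flowing through the singularity}

A shrinker $g$ generates a Ricci flow for $\tau<0$, and an expander generates one for $\tau>0$. In both cases, the metric at time $\tau$ is isometric to $2\,|\tau|\,g$. A shrinker and an expander with the same cone therefore give a flow through a singularity. In \cite{FIK} such a flow contracts a projective space, and in \cite{AK} it can trade one sphere for another. The next theorem shows that homology can also appear where there was none.

\begin{Thm}\label{t:flow}
The cone in Theorem \ref{t:main} is also the asymptotic cone of a complete gradient expander on $\HP^2\setminus\{{\rm pt}\}$. Thus, there are complete Ricci flows on $\RR^8$ for $\tau<0$ and on $\HP^2\setminus\{{\rm pt}\}$ for $\tau>0$ that converge to the same cone as $\tau\to0$.
\end{Thm}

Complete expanders on this manifold were constructed by Wink, \cite{W}, and their asymptotics were studied in \cite{Ch3}. What we need is that a prescribed cone is attained. This comes from a degree argument, in the spirit of \cite{BC}.

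\section{The deficit in added dimensions}

In this section, we write the Einstein and shrinker equations as one system depending on $\delta=1/N$, and we find the equations for the deficit.

\subsection{Adding a sphere}

Set $x=b^2/c^2$. The Ricci curvature of $g_{b,c}$ has eigenvalues $r_1$ and $r_2$, of multiplicities $3$ and $4$, where (see, e.g., section $2$ of \cite{Ch2})
\begin{align}\label{e:ri}
r_1=\frac{2+4x^2}{b^2}\,,\qquad r_2=\frac{12x-6x^2}{b^2}\,,\qquad r_1-r_2=\frac{2\,(1-x)\,(1-5x)}{b^2}\,.
\end{align}
It is Einstein when $x=1$ (round) and when $x=\frac15$ (Jensen). If $x\leq1$, then $0<r_i\leq6/b^2$. Let $R_0=3r_1+4r_2$ be the scalar curvature. When $b$ and $c$ depend on $t$, set $L_1=b'/b$, $L_2=c'/c$ and
\begin{align}
P=L_1-L_2\,,\qquad S=3L_1+4L_2\,,\qquad Q=3L_1^2+4L_2^2=\frac{S^2}{7}+\frac{12}{7}\,P^2\,.
\end{align}
Note that $x'=2xP$ and $R_0'=-2\,(3r_1L_1+4r_2L_2)$.

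For the metric $dt^2+g_{b,c}+a^2g_{\SS^N}$, define
\begin{align}\label{e:ky}
\delta=\frac1N\,,\qquad k=N\,\frac{a'}{a}\,,\qquad y=N\left(1-\frac{N-1}{a^2}\right)\,,\qquad H=S+k\,.
\end{align}
The Einstein equation with constant one (see \cite{EW}) becomes
\begin{gather}
L_i'+HL_i=r_i-1\,,\qquad k'+Hk=-y\,,\qquad y'=2k\,(1-\delta y)\,,\label{e:sys}\\
H'=-1-Q-\delta k^2\,.\label{e:H}
\end{gather}
Conversely, a solution with $\delta=1/N$ and $\delta y<1$ determines $a$ by \eqref{e:ky}. The condition $\delta y<1$ is preserved by \eqref{e:sys}. Given \eqref{e:sys}, equation \eqref{e:H} is equivalent to the vanishing of
\begin{align}\label{e:C}
\cC=H^2-Q-\delta k^2-R_0+y+6\,,
\end{align}
and \eqref{e:sys} alone gives $\cC'=-2H\cC$.

These equations make sense for every $\delta\in[0,\frac12]$. When $\delta=0$, they say exactly that $dt^2+g_{b,c}$ satisfies the shrinker equation with $f=-y/2$. A {\it solution} will mean a solution of \eqref{e:sys} and \eqref{e:H}, and $(0,T)$ will be its maximal interval. Let $v>0$ satisfy $v'=Hv$, so that
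\begin{align}\label{e:flux}
(vL_i)'=v\,(r_i-1)\,,\qquad (vP)'=v\,(r_1-r_2)\,.
\end{align}
We will use the constants $\beta_\delta=\frac{8}{1+7\delta}\in(1,8]$ and $K=\frac{\delta}{1+7\delta}\leq\frac19$. The solutions that close up at the origin are described by the next lemma, which is proven in the appendix.

\begin{Lem}\label{l:ivp}
For $\delta\in[0,\frac12]$, $\sigma\geq0$ and $0\leq\beta\leq\beta_\delta$, there is a solution that is analytic in $(t,\sigma,\beta,\delta)$ up to $t=0$, with $b,c,k$ odd in $t$, with $y$ even, and with
\begin{align}
b=t+O(t^3),\quad x=1-\sigma t^2+O(t^4),\quad y=\beta+O(t^2),\quad k=-\frac{\beta t}{8}+O(t^3).\notag
\end{align}
The metric $dt^2+g_{b,c}$ and the function $y$ are smooth at the origin of $\RR^8$. If $\sigma=0$, then $x\equiv1$. If $\beta=0$, then $k\equiv y\equiv0$.
\end{Lem}

\subsection{Equations for the deficit}

Define
\begin{align}
D=(1-\delta)\,k^2+y-\beta_\delta\,,\qquad Z=y-1+(1-\delta)\,kH\,.
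\end{align}
When $\delta=1/N$, the function $D$ is the deficit \eqref{e:defD}. When $\delta=0$, we have $R=8-\Delta f=8+k'+Sk=-D$. The constraint $\cC=0$ and the definition of $Z$ can be written as
\begin{gather}
R_0-D+Q-S^2-2Sk=6+\beta_\delta\,,\label{e:con}\\
Z=D+(1-\delta)\,Sk+\beta_\delta-1\,.\label{e:Z}
\end{gather}

\begin{Pro}\label{p:def}
For every $\delta\in[0,\frac12]$, we have
\begin{gather}
D'=-2kZ\,,\label{e:D1}\\
Z'+\left((1+\delta)\,k+\frac87\,S\right)Z=\left(\frac17+\delta\right)SD-\frac{12}{7}\,(1-\delta)\,kP^2\,.\label{e:D2}
\end{gather}
\end{Pro}

\begin{proof}
The first equation is immediate from \eqref{e:sys}. Using also \eqref{e:H} gives
\begin{align}
Z'=2k\,(1-\delta y)-(1-\delta)\,H\,(Hk+y)-(1-\delta)\,k\,(1+Q+\delta k^2)\,.\notag
\end{align}
Add $((1+\delta)k+\frac87S)\,Z$ and substitute $H=S+k$ and $Q=\frac17S^2+\frac{12}7P^2$. The terms containing $y$ sum to $(\frac17+\delta)\,Sy$. The other terms that are linear in $S$ and $k$ sum to $-\frac87S=-(\frac17+\delta)\,S\beta_\delta$. The cubic terms sum to $(1-\delta)\,[(\frac17+\delta)\,Sk^2-\frac{12}7kP^2]$. This is \eqref{e:D2}.
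\end{proof}

\subsection{Vanishing of the deficit}

A solution is {\it admissible} at $t$ if
\begin{align}\label{e:adm}
L_1>0\,,\qquad P<0\,,\qquad D<0\,.
\end{align}
It is {\it weakly admissible} if $x\leq1$ and the non-strict inequalities hold. While a solution is weakly admissible, $b$ and $c$ are nondecreasing and $x$ is nonincreasing.

\begin{Lem}\label{l:end}
Suppose that a solution is weakly admissible on all of $(0,T)$. Then $H\to-\infty$ as $t\to T$ and, wherever $H\leq0$,
\begin{align}\label{e:14}
S^2\leq S\,|k|\leq14\,,\qquad |D|\leq14\,.
\end{align}
Moreover, $\int^TH=-\infty$, so $vL_i\to0$ as $t\to T$. If $\delta=0$, then $T=\infty$.
\end{Lem}

\begin{proof}
Since $H'\leq-1$, the first claim is clear if $T=\infty$. Suppose that $T<\infty$ and $H$ is bounded below. Then $Q$ is integrable near $T$ by \eqref{e:H}, so $b$ and $c$ have positive limits. By \eqref{e:sys}, the $L_i$ are bounded, and hence so are $k=H-S$ and $y$. The solution then extends past $T$, which is a contradiction.

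If $H\leq0$, then $-k\geq S\geq0$. Thus, \eqref{e:con} gives $R_0+|D|+Q+S|k|\leq14$, which proves \eqref{e:14}. It follows that $H'=-\delta H^2+O(1)$ near $T$. If $\delta=0$, this forces $T=\infty$. If $\delta>0$, then $T<\infty$ and $(T-t)\,H\to-1/\delta$. In both cases, $\int^TH=-\infty$.
\end{proof}

\begin{Pro}\label{p:rigid}
Suppose that either $x\equiv1$ and $\ell=1$, or $x\equiv\frac15$ and $\ell=\frac35$. Suppose that $b\to0$, $b'\to\ell$, $k=O(t)$ and $y=O(1)$ as $t\to0$. If the solution is weakly admissible on $(0,T)$, then $D\equiv0$. Moreover, $\phi=b/\ell$ and a suitable normalization of $v$ are given by
\begin{align}
\phi&=\frac{\sin(\sqrt K\,t)}{\sqrt K}\,,& v&=\phi^7\,(\phi')^{1/\delta}\,,& T&=\frac{\pi}{2\sqrt K}&&{\text{if }}\delta>0\,,\notag\\
\phi&=t\,,& v&=t^7\,\e^{-t^2/2}\,,& T&=\infty&&{\text{if }}\delta=0\,.\notag
\end{align}
\end{Pro}

\begin{proof}
Let $I>0$ satisfy $I'/I=(1+\delta)\,k+\frac87S$. Since $P\equiv0$, equation \eqref{e:D2} gives
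\begin{align}
(IZ)'=\left(\frac17+\delta\right)I\,S\,D\leq0\,.
\end{align}
Near $t=0$, the function $Z$ is bounded and $I=O(t^8)$. Near $T$, the function $Z$ is bounded by \eqref{e:Z} and \eqref{e:14}, while $I\to0$ by Lemma \ref{l:end}. Thus $IZ$ is monotone and goes to zero at both ends, so $Z\equiv0$ and $SD\equiv0$. By \eqref{e:D1}, $D$ is constant. It vanishes since $S>0$ near $t=0$.

Now \eqref{e:Z} gives $Sk=-\frac78\beta_\delta$, so $S>0$ everywhere, and \eqref{e:con} becomes $\frac67S^2=R_0-42K$. Since $r_1=r_2=6/\phi^2$ and $S=7\phi'/\phi$, this says that $(\phi')^2=1-K\phi^2$. The formulas follow from this and $k=-\frac{\beta_\delta}{8}\,\phi/\phi'$.
\end{proof}

\section{Bounds that do not depend on the dimension}

Consider the solutions from Lemma \ref{l:ivp} with $\sigma>0$. At $t=0$, the functions $tL_1$, $P/t$ and $D$ have the values $1$, $-\sigma$ and $\beta-\beta_\delta$. Thus, if $\beta<\beta_\delta$, the solution is admissible for small $t>0$. We say that it {\it exits} if \eqref{e:adm} fails somewhere in $(0,T)$, and we let $t_*$ be the first such time. The exit has
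\begin{align}
{\text{type 1 if }}L_1(t_*)=0\,,\qquad{\text{type 2 if }}P(t_*)=0\,,\qquad{\text{type 3 if }}D(t_*)=0\,.\notag
\end{align}
An exit may have more than one type. When $\beta=\beta_\delta$, we declare that the solution exits at $t_*=0$, with type $3$ only. This section is devoted to the following uniform bounds.

\begin{Thm}\label{t:bounds}
There are $0<\sigma_0<\sigma_1$, independent of $\delta\in[0,\frac12]$ and $\beta\in[0,\beta_\delta]$, so that:
\begin{enumerate}
\item If $0<\sigma\leq\sigma_0$, then the solution exits and the exit does not have type $2$.
\item If $\sigma\geq\sigma_1$, then the solution exits and the exit does not have both types $1$ and $3$.
\end{enumerate}
\end{Thm}

We will use twice that no solution has a point where
\begin{align}\label{e:corner}
L_1=L_2=D=0\quad{\text{and}}\quad r_2\leq r_1\leq1\,.
\end{align}
Indeed, at such a point \eqref{e:con} would give $7\geq R_0=6+\beta_\delta>7$. Note also that $r_1\leq1$ at an exit of type $1$ and $r_2\leq r_1$ at an exit of type $2$, by \eqref{e:flux}.

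\subsection{Nearly round solutions}

\begin{Lem}\label{l:mono}
Suppose that $\sigma>0$, the solution is weakly admissible on $(0,t_*)$ for some $t_*\leq T$, and $vP\to0$ as $t\to t_*$. Then $x_*=\lim_{t\to t_*}x$ satisfies
\begin{align}
x(t)\left(1-\frac{6}{b^2(t)}\right)\leq x_*<\frac15\qquad{\text{for all }}t\in(0,t_*)\,.
\end{align}
\end{Lem}

\begin{proof}
By \eqref{e:flux}, we have $\int_0^{t_*}v\,(r_1-r_2)=0$. The integrand is negative for small $t$, so it is positive somewhere. There $x<\frac15$ by \eqref{e:ri}, and hence $x_*<\frac15$.

For the lower bound, we may assume that $b^2(t)>6$. Since $b$ is nondecreasing and $0<r_i\leq6/b^2$, equation \eqref{e:flux} gives
\begin{align}
-vP\,(t)\leq\frac{6}{b^2(t)}\int_t^{t_*}v\,,\qquad vL_1\,(t)\geq\left(1-\frac{6}{b^2(t)}\right)\int_t^{t_*}v\,.\notag
\end{align}
Therefore $(\log x)'=2P\geq-\frac{12}{b^2-6}\,\frac{b'}{b}$. This says that $x\,(1-6/b^2)$ is nondecreasing where $b^2>6$, and the bound follows.
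\end{proof}

\begin{proof}[Proof of (1) in Theorem \ref{t:bounds}]
If (1) fails, then there are solutions with $\sigma_j\to0$, each of which either has an exit of type $2$ at a time $t_j$, or never exits. In the second case, set $t_j=T_j$. Lemma \ref{l:mono} applies in both cases, by Lemma \ref{l:end}.

A subsequence converges, uniformly on compact subsets of $[0,T)$, to a solution with $x\equiv1$. Since $x_j$ drops below $\frac15$ before $t_j$, we must have $\liminf t_j\geq T$. Thus the limit is weakly admissible on $(0,T)$. By Proposition \ref{p:rigid} and $K\leq\frac19$, there is $t<T$ with $b^2(t)>8$. Lemma \ref{l:mono} now gives
\begin{align}
\frac15\geq\lim_{j\to\infty}x_j(t)\left(1-\frac{6}{b_j^2(t)}\right)>\frac14\,,\notag
\end{align}
which is a contradiction.
\end{proof}

\subsection{Solutions near Jensen's cone}

As $\sigma\to\infty$, a small Ricci-flat bubble forms at the origin and the rest of the solution has $x$ close to $\frac15$. The next lemma makes this precise. It is a version of B\"ohm's convergence theorem, \cite{Bo}, and is proven in the appendix.

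\begin{Lem}\label{l:jensen}
Suppose that $\sigma_j\to\infty$, $\delta_j\to\delta$ and $0\leq\beta_j\leq\beta_{\delta_j}$. After passing to a subsequence and translating in $t$, the solutions converge smoothly on compact subsets of $(0,T)$ to a solution with $x\equiv\frac15$. The limit has $b\to0$, $b'\to\frac35$, $k=O(t)$ and $y=O(1)$ as $t\to0$. Moreover, there is $t_0\in(0,T)$ so that $b_j\leq1$ for $t\leq t_0$.
\end{Lem}

The instability that we need is the following failure of a Hardy inequality.

\begin{Lem}\label{l:unstable}
If $\phi$, $v$ and $T$ are as in Proposition \ref{p:rigid}, then there is $\eta\in C_c^\infty(0,T)$ with
\begin{align}
\int\frac{\phi^2\,(\eta')^2}{v}<\frac{80}{9}\int\frac{\eta^2}{v}\,.
\end{align}
\end{Lem}

\begin{proof}
Set $L=\phi'/\phi$ and $\eta_0=vL/\phi^2$. We have $L'+HL=6/\phi^2-1$ and $L^2=1/\phi^2-K$, so
\begin{align}
\frac{\phi^2\,\eta_0'}{v}=L'+HL-2L^2=\frac{4}{\phi^2}-1+2K\,.\notag
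\end{align}
Differentiating gives $(\phi^2\eta_0'/v)'=-8\,\eta_0/v$. Hence, if $\eta=\chi\,\eta_0$ with $\chi\in C_c^\infty(0,T)$, then
\begin{align}\label{e:cut}
\int\frac{\phi^2\,(\eta')^2-8\,\eta^2}{v}=\int\frac{v\,(\phi')^2}{\phi^4}\,(\chi')^2\,.
\end{align}
The weight on the right is $O(t^3)$ at $t=0$. At the other end, it is $O((T-t)^2)$ if $\delta>0$ and has gaussian decay if $\delta=0$. We can therefore make \eqref{e:cut} as small as we like while keeping $\chi=1$ on a fixed interval. The lemma follows since $\frac{80}{9}>8$.
\end{proof}

\begin{proof}[Proof of (2) in Theorem \ref{t:bounds}]
If (2) fails, then there are solutions with $\sigma_j\to\infty$, each of which either has an exit of types $1$ and $3$ at a time $t_j$, or never exits. In the second case, set $t_j=T_j$. Pass to the limit in Lemma \ref{l:jensen}. At an exit of type $1$ we have $r_1\leq1$, so $b^2\geq2$. Hence $t_j>t_0$.

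If a subsequence of the $t_j$ converged to a time less than $T$, then the limit would satisfy \eqref{e:corner} at that time. Thus $\liminf t_j\geq T$, the limit is weakly admissible on $(0,T)$, and Proposition \ref{p:rigid} applies to it.

For any solution, $b^2\,(vP)'/v=2\,(1-x)\,(1-5x)$. Differentiating this shows that $u=-vP$ satisfies
\begin{align}
\left(\frac{b^2\,u'}{v}\right)'+8x\,(3-5x)\,\frac{u}{v}=0\,.\notag
\end{align}
Let $\eta$ be given by Lemma \ref{l:unstable}. For large $j$, the function $u_j$ is positive on an interval containing the support of $\eta$. Multiplying its equation by $\eta^2/u_j$, integrating by parts and using the Cauchy--Schwarz inequality gives
\begin{align}
\int\frac{b_j^2\,(\eta')^2}{v_j}\geq\int8x_j\,(3-5x_j)\,\frac{\eta^2}{v_j}\,.\notag
\end{align}
Normalize $v_j(t_0)=v(t_0)$ and let $j\to\infty$. Then $b_j^2\to\frac{9}{25}\,\phi^2$ and $8x_j(3-5x_j)\to\frac{16}{5}$. Since $\frac{16}{5}\cdot\frac{25}{9}=\frac{80}{9}$, this contradicts the choice of $\eta$.
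\end{proof}

\section{The shrinker as a limit of Einstein metrics}

We will now prove Theorems \ref{t:main} and \ref{t:limit}. The elliptic solutions come from the next proposition.

\begin{Pro}\label{p:exist}
For each $\delta=1/N$ with $N\geq2$, there is $(\sigma,\beta)\in[\sigma_0,\sigma_1]\times[0,\beta_\delta]$ whose solution never exits.
\end{Pro}

The topological input is the Poincar\'e--Miranda theorem. It says that two continuous functions $F$ and $G$ on a rectangle have a common zero if $F\leq0$ on one side and $F\geq0$ on the opposite side, and the same holds for $G$ on the other pair of sides.

\subsection{Crossing the walls}

\begin{Lem}\label{l:cross}
Let $\sigma>0$. If $\beta<\beta_\delta$ and the solution exits at $t_*$, then one of the inequalities in \eqref{e:adm} is strictly reversed just after $t_*$. If $\beta=\beta_\delta$, then $D>0$ for small $t>0$.
\end{Lem}

\begin{proof}
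Suppose first that $P(t_*)=0$, so $P'=r_1-r_2\geq0$ there. If equality held, then $P$ would vanish identically by uniqueness for the ODE. This is impossible since $\sigma>0$. Thus $P'(t_*)>0$, and we may assume from now on that $P(t_*)<0$.

If $L_1(t_*)=0$, then $L_2>0$ and $L_1'\leq0$ at $t_*$. If $L_1'$ vanished, then $L_1''=r_1'=-16\,b^2L_2/c^4<0$, so $L_1$ would be negative just before $t_*$. Hence $L_1'(t_*)<0$.

If $D(t_*)=0$, then $D'(t_*)\geq0$. Suppose that $D'(t_*)=0$, so $kZ=0$ by \eqref{e:D1}. If $k=0$, then $y=\beta_\delta$ and $Z=\beta_\delta-1$, which gives $D''=2yZ>0$. If $k\neq0$, then $Z=0$ and \eqref{e:D2} gives
\begin{align}
D''=-2kZ'=\frac{24}{7}\,(1-\delta)\,k^2P^2>0\,.\notag
\end{align}
In either case, $D$ would be positive just before $t_*$. Hence $D'(t_*)>0$.

Finally, let $\beta=\beta_\delta$, so $D(0)=0$. The function $Z$ is analytic at $t=0$. It does not vanish identically, since otherwise $D\equiv0$ and $kP^2\equiv0$. If its leading term is $z\,t^m$, then $D=O(t^{m+2})$ by \eqref{e:D1}. Comparing leading terms in \eqref{e:D2} gives
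\begin{align}
(m+8)\,z\,t^{m-1}=\frac{3}{14}\,(1-\delta)\,\beta\,\sigma^2\,t^3\,.\notag
\end{align}
Thus $z>0$ and $D'=-2kZ>0$ for small $t>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:exist}]
Suppose that every solution with parameters in the rectangle exits. Let $A_i$ be the set of parameters whose exit has type $i$.

The functions $tL_1$, $P/t$ and $D$ are continuous in $(t,\sigma,\beta)$ up to $t=0$. Together with Lemma \ref{l:cross}, this shows that $t_*$ is continuous where $\beta<\beta_\delta$. It also shows that all parameters near the side $\beta=\beta_\delta$ have an exit of type $3$ only. Hence the $A_i$ are closed. They cover the rectangle, and $A_1\cap A_2\cap A_3=\emptyset$ by \eqref{e:corner}. On the side $\beta=0$, we have $D\equiv-\beta_\delta$, so this side lies in $A_1\cup A_2$.

By Theorem \ref{t:bounds}, the closed sets
\begin{align}
E_0=(A_1\cap A_3)\cup\{\sigma=\sigma_0\}\,,\qquad E_1=(A_2\cap A_3)\cup\{\sigma=\sigma_1\}\notag
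\end{align}
are disjoint. The Poincar\'e--Miranda theorem gives a common zero of
\begin{align}
F=\dist(\cdot\,,A_1\cup A_2)-\dist(\cdot\,,A_3)\,,\qquad G=\dist(\cdot\,,E_0)-\dist(\cdot\,,E_1)\,.\notag
\end{align}
Since the $A_i$ cover, a zero of $F$ lies in $(A_1\cup A_2)\cap A_3\subset E_0\cup E_1$. But $G$ does not vanish on $E_0\cup E_1$, which is a contradiction.
\end{proof}

\subsection{Taking the limit}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:limit}]
Let $(\sigma_N,\beta_N)$ be given by Proposition \ref{p:exist}. The corresponding solution defines an Einstein metric on $\{t<T_N\}\times\SS^N$ with $D_N<0$. Since $\sigma_0$ and $\sigma_1$ do not depend on $N$, a subsequence of the parameters converges to some $(\sigma,\beta)$ with $\sigma\geq\sigma_0>0$.

By Lemma \ref{l:ivp} and continuous dependence, the solutions converge smoothly on compact subsets of $[0,T)$ to the solution with parameters $(\sigma,\beta)$ and $\delta=0$. The limit is weakly admissible on $(0,T)$, so $T=\infty$ by Lemma \ref{l:end}, and $T_N\to\infty$. Thus $g=dt^2+g_{b,c}$ is a complete shrinker on $\RR^8$ with $R=-D\geq0$. Since $k_N\to k=-f'$, we get the convergence in Theorem \ref{t:limit}. If $g$ were flat, then $b''=c''=0$ and $x\equiv1$, contrary to $\sigma>0$.

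It remains to find the asymptotics. By \eqref{e:14}, we have $Q\leq S^2=O(H^{-2})$, so \eqref{e:H} gives $H=-t+O(1)$ and $-2\leq H'\leq-1$ for large $t$. It follows that
\begin{align}\label{e:tail}
\frac{1}{v(t)}\int_t^\infty v=\frac1t+O(t^{-2})\,.
\end{align}
By \eqref{e:flux} and Lemma \ref{l:end}, we also have
\begin{align}\label{e:Lint}
L_i(t)=\frac{1}{v(t)}\int_t^\infty v\,(1-r_i)\,,\qquad\int_0^\infty v\,(1-r_1)=0\,.
\end{align}
The function $r_1$ is nonincreasing by \eqref{e:ri}, and it is large near $t=0$. The second identity therefore gives $\epsilon\in(0,1)$ with $r_1\leq1-\epsilon$ for large $t$. The first then gives $L_1\geq\epsilon/(2t)$, so $0<r_i\leq6/b^2=O(t^{-\epsilon})$. Using \eqref{e:tail} and \eqref{e:Lint} again,
\begin{align}
L_i=\frac1t+O(t^{-1-\epsilon})\,.\notag
\end{align}
Hence $b/t$ and $c/t$ have positive limits $b_\infty$ and $c_\infty$. Lemma \ref{l:mono} gives $5\,b_\infty^2<c_\infty^2$. By Lemma \ref{l:cone} below, $g$ is asymptotic to $C_{b_\infty,c_\infty}$, and this cone has nonnegative scalar curvature since $R\geq0$.
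\end{proof}

\section{Creating topology}

The space $\HP^2\setminus\{{\rm pt}\}$ is the $\RR^4$-bundle over $\SS^4$ whose sphere bundle is the Hopf fibration. The scalar curvature of $C_{b,c}$ is $\cR/r^2$, where
\begin{align}\label{e:cR}
\cR=R_0-42=\frac{6+48x-12x^2}{b^2}-42\,.
\end{align}
Theorem \ref{t:flow} follows from Theorem \ref{t:main} and the next result.

\begin{Thm}\label{t:exp}
Every cone $C_{b,c}$ with $x<\frac15$ and $\cR\geq0$ is the asymptotic cone of a complete gradient expander on $\HP^2\setminus\{{\rm pt}\}$.
\end{Thm}

With $k=-f'$, $f=-y/2$ and $H=S+k$ as before, the expander equation for $dt^2+g_{b,c}$ is
\begin{gather}
L_i'+HL_i=r_i+1\,,\qquad k'+Hk=y\,,\qquad y'=2k\,,\label{e:esys}\\
H'=1-Q\,,\qquad H^2=Q+R_0+y+6\,.\label{e:econ}
\end{gather}
The two equations in \eqref{e:econ} are equivalent given \eqref{e:esys}, and $R=y-k^2-8$. For each $c_0>0$ and $\beta\geq4$, the appendix gives a solution that is smooth at the zero section, depends continuously on $(c_0,\beta)$, and has
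\begin{align}
b(0)=0\,,\qquad b'(0)=1\,,\qquad c(0)=c_0\,,\qquad y(0)=\beta\,.\notag
\end{align}
Here $v$ is comparable to $t^3$ near $t=0$, so $vL_i$ and $vk$ vanish there.

\subsection{Estimates for the expanders}

\begin{Lem}\label{l:eglobal}
The solution exists for all $t>0$, with $L_i>0$, $x<\frac13$ and $0<k<\sqrt y<H$. Moreover, $b\to\infty$. Where $b\geq1$, we have $L_i\leq3$ and $S\leq15$.
\end{Lem}

\begin{proof}
The equations $(vk)'=vy$ and $y'=2k$ give $k>0$ and $y\geq\beta$. As long as $x<\frac13$, we have $(vL_i)'>0$, so $L_i>0$. On this interval, $W=x^2b^2P^2$ satisfies
\begin{align}
W'=-(12L_2+2k)\,W+2x\,(1-x)\,(1-5x)\,x'\,.\notag
\end{align}
Since $W(0)=x(0)=0$, we get $0\leq W\leq x^2\,(1-4x+\frac52x^2)$. The right side is negative at $x=\frac13$, so $x$ never reaches $\frac13$.

Next, $(y-k^2)'=2k\,(1-(y-k^2)+Sk)$, so $y-k^2$ stays positive. By \eqref{e:econ}, we have $H>\sqrt y$, and $H\leq t+C$ for $t$ away from zero. Thus $H$, and with it $Q$, $y$ and $k$, is bounded on finite intervals away from zero. This gives existence for all $t$. For large $t$, we get $L_1\geq v^{-1}\int_{t-1}^tv\geq\frac{1}{2\,(t+C)}$, so $b\to\infty$.

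Finally, \eqref{e:esys} gives $bb''\leq-2(b')^2+6+b^2$ and $cc''\leq-3(c')^2+12+c^2$. Therefore the inequalities $(b')^2<3+\frac12b^2$ and $(c')^2<4+\frac13c^2$, which hold at $t=0$, are preserved. Since $c>b$, they give the last claim.
\end{proof}

\begin{Lem}\label{l:econe}
The expander is asymptotic to a cone $C_{b_\infty,c_\infty}$, where $b_\infty$ and $c_\infty$ are continuous in $(c_0,\beta)$ and satisfy
\begin{align}\label{e:ebounds}
b_\infty\leq\frac{\e^{44}}{\sqrt\beta}\,,\qquad c_\infty\geq\frac{c_0}{\sqrt\beta}\,.
\end{align}
\end{Lem}

\begin{proof}
The functions $m_i=L_i-k/y$ are the logarithmic derivatives of $b/\sqrt y$ and $c/\sqrt y$. They satisfy
\begin{align}\label{e:mi}
m_i'+Hm_i=r_i+\frac{2k^2}{y^2}>0\,,
\end{align}
so $m_i>0$ and both ratios are increasing. Define $t_0$ by $b(t_0)=1$ and set $y_0=y(t_0)\geq\beta\geq4$. These depend continuously on the parameters. For $t\geq t_0$, we have $b^2\geq y/y_0$, so the right side of \eqref{e:mi} is at most $7y_0/y$.

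The function $\theta=k/\sqrt y=(\sqrt y)'$ satisfies
\begin{align}
\theta'=\sqrt y\,(1-\theta^2)-S\theta-\frac{\theta^2}{\sqrt y}\,.\notag
\end{align}
If $t\geq t_0$ and $\theta\leq\frac1{10}$, then $\theta'\geq\frac25$. Hence $\theta\geq\frac1{10}$ for $t\geq t_0+1$, and it follows that $\int_t^\infty y^{-3/2}\leq6/y(t)$ for $t\geq t_0$.

Since $H>\sqrt y$ and $y$ is increasing, \eqref{e:mi} gives $(m_i/\sqrt y)'\leq-m_i+7y_0\,y^{-3/2}$. Integrating and using $m_i\leq3$, we get
\begin{align}\label{e:mtail}
\int_t^\infty m_i\leq\frac{3}{\sqrt{y(t)}}+\frac{42\,y_0}{y(t)}\qquad{\text{for }}t\geq t_0\,.
\end{align}
The right side goes to zero, locally uniformly in the parameters. Thus $b/\sqrt y$ and $c/\sqrt y$ have limits $b_\infty$ and $c_\infty$ that depend continuously on $(c_0,\beta)$. Taking $t=t_0$ in \eqref{e:mtail} gives the first bound in \eqref{e:ebounds}, and the monotonicity of $c/\sqrt y$ gives the second.

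Since $H>\sqrt y\geq t/C$ for large $t$, equation \eqref{e:mi} gives $m_i=O(t^{-3})$, so $L_i=O(t^{-1})$. Since $\sqrt y-S<k<\sqrt y$, we get $\theta\to1$. Hence $\sqrt y/t\to1$ and $H/t\to1$, and Lemma \ref{l:cone} applies.
\end{proof}

\subsection{Prescribing the cone}

\begin{proof}[Proof of Theorem \ref{t:exp}]
Let $\bar x<\frac15$ and $\bar\cR\geq0$ be the values of $x$ and $\cR$ on the given cone. Let $x_\infty\leq\frac13$ and $\cR_\infty$ be their values on the cone of the expander with parameters $(c_0,\beta)$. By \eqref{e:cR}, it suffices to find parameters with $x_\infty=\bar x$ and $\cR_\infty=\bar\cR$. We will check the four sides of a rectangle.

\vskip1mm
{\it The side $\beta=4$.} Here $R(0)=-4$, and $R>-8$ everywhere by Lemma \ref{l:eglobal}. Let $\Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle$ and $\psi=\e^f$. We have the standard identity $\Delta_fR=-2R-2\,|\Ric|^2$, and $\Delta_f\psi=-(R+8)\,\psi$. Since $|\Ric|^2\geq R^2/8$,
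\begin{align}
\left(v\,(R'\psi-R\,\psi')\right)'\leq\frac34\,v\,\psi\,R\,(R+8)\,.\notag
\end{align}
Thus $R/\psi$ decreases as long as $R<0$, so $R<0$ everywhere. It follows that $\cR_\infty\leq0\leq\bar\cR$ for every $c_0$.

\vskip1mm
{\it The side $\beta=\beta_1$.} By \eqref{e:cR} and \eqref{e:ebounds}, we have $\cR_\infty\geq6\,\e^{-88}\beta-42$. Fix $\beta_1>4$ so large that $\cR_\infty\geq\bar\cR$ for every $c_0$.

\vskip1mm
{\it The side where $c_0$ is large.} By \eqref{e:ebounds}, we have $x_\infty\leq\e^{88}/c_0^2$. This is at most $\bar x$ for large $c_0$.

\vskip1mm
{\it The side where $c_0$ is small.} The function $U(x)=2/x-10x+12\log x$ is decreasing on $(0,\frac15]$. By \eqref{e:ri} and \eqref{e:esys},
\begin{align}\label{e:energy}
\left(c^2P^2+U(x)\right)'=-2\,(H-L_2)\,c^2P^2\leq0\,.
\end{align}
As $c_0\to0$ with $\beta\in[4,\beta_1]$, the rescaled solutions converge to the Ricci-flat metric of Bryant and Salamon, \cite{BS}; see the end of Subsection \ref{s:ivp}. Along that metric, $x\to\frac15$ and $c^2P^2=(1-5x)^2/x\to0$. Thus, for all small $c_0$ and all $\beta\in[4,\beta_1]$, the scale-invariant quantity $c^2P^2+U(x)$ drops below $U(\bar x)$. By \eqref{e:energy}, we get $U(x_\infty)<U(\bar x)$, so $x_\infty>\bar x$.

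\vskip1mm
The Poincar\'e--Miranda theorem now gives a common zero of $\cR_\infty-\bar\cR$ and $x_\infty-\bar x$.
\end{proof}

\appendix

\section{}

\subsection{Singular initial values}\label{s:ivp}

Let $\lambda=1$ for \eqref{e:sys}, and let $\lambda=-1$ and $\delta=0$ for \eqref{e:esys}. Set $u_i=bL_i$, $\kappa=bk$, $\rho=b^2$, $\omega=b^2y$ and $h=bH=3u_1+4u_2+\kappa$. Write a dot for $\frac{d}{ds}=b\,\frac{d}{dt}$. Both systems become
\begin{equation}\label{e:vf}
\begin{aligned}
\dot u_1&=(u_1-h)\,u_1+2+4x^2-\lambda\rho\,, &\quad \dot x&=2\,(u_1-u_2)\,x\,,\\
\dot u_2&=(u_1-h)\,u_2+12x-6x^2-\lambda\rho\,, & \dot\rho&=2u_1\rho\,,\\
\dot\kappa&=(u_1-h)\,\kappa-\lambda\omega\,, & \dot\omega&=2u_1\omega+2\kappa\,(\rho-\delta\omega)\,.
\end{aligned}
\end{equation}
We need three zeros of this vector field, all with $\kappa=\rho=\omega=0$. Their linearizations do not depend on $\delta$. They are block triangular (at the first two zeros, use $u_1-u_2$ in place of $u_2$), with the following eigenvalues:
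\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|c}
 & $(x,u_1,u_2)$ & positive & negative\\ \hline
$p_1$ & $(1,1,1)$ & $2,\,2,\,2$ & $-6,\,-8,\,-12$\\
$p_2$ & $(\frac15,\frac35,\frac35)$ & $\frac65,\,\frac65$ & $-\frac85,\,-2,\,-\frac{18}5,\,-\frac{36}5$\\
$p_3$ & $(0,1,0)$ & $2,\,2,\,2$ & $-2,\,-2,\,-4$
\end{tabular}
\end{center}
In each case, the positive eigenvalue $\nu$ is semisimple. The components $(x,\rho,\omega)$ are coordinates on its eigenspace at $p_1$ and $p_3$, and $(\rho,\omega)$ are coordinates at $p_2$.

We use the following form of the unstable manifold theorem, which applies since no $j\nu$ with $j\geq2$ is an eigenvalue; see \cite{CFL}. There is a map $\Psi(\xi)=p_i+\xi+O(|\xi|^2)$, defined for small $\xi$ in the eigenspace and analytic in $(\xi,\delta)$, so that $s\mapsto\Psi(\e^{\nu s}\xi)$ is an orbit. Every orbit that stays close to $p_i$ for all negative $s$ has this form. If $\xi$ is tangent to an invariant affine subspace through $p_i$, then its orbit lies in that subspace.

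\begin{proof}[Proof of Lemma \ref{l:ivp}]
Take the orbit from $p_1$ with $\xi=(-\sigma,1,\beta)$. All of the variables are analytic in $\e^{2s}$, and $t=\int_{-\infty}^sb\,ds$ is an odd analytic function of $\e^s$ with derivative one at zero. This gives the parities and expansions. The function $v^2\cC$ is constant, while $\cC=O(t^{-2})$ and $v=O(t^7)$, so $\cC\equiv0$. The last two claims hold because $\{x=1,\,u_1=u_2\}$ and $\{\kappa=\omega=0\}$ are invariant.

With $t$ the distance to the origin, the tensors $t^4g_1$ and $t^4g_2$ are polynomial on $\RR^8$. The metric differs from the Euclidean one by $(b^2-t^2)\,g_1+(c^2-t^2)\,g_2$, so it is smooth.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:jensen}]
After translating $s$, the $j$-th orbit $z_j$ has $\xi_j=(-1,1/\sigma_j,\beta_j/\sigma_j)$. These converge to the orbit with $\xi=(-1,0,0)$, which has $\kappa=\rho=\omega=0$. We first show that this orbit tends to $p_2$. Set $q=u_1-u_2$ and $V(x)=x^{-4/7}(6+48x-12x^2)$. The equation $b^2\cC=0$ passes to the limit, and together with \eqref{e:vf} it gives
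\begin{align}
\frac67\,x^{-4/7}h^2=V(x)+\frac{12}{7}\,x^{-4/7}q^2\,,\qquad\frac{d}{ds}\left(x^{-4/7}h^2\right)=-\frac{24}{7}\,x^{-4/7}\,h\,q^2\,.\notag
\end{align}
The function $V$ is positive on $(0,1]$, blows up at $0$, decreases on $(0,\frac15)$ and increases on $(\frac15,1)$. The orbit starts into $\{x<1\}$ with $h>0$, and $\frac67x^{-4/7}h^2$ drops below $V(1)$ at once. Therefore the forward orbit stays in a compact subset of $\{0<x<1,\,h>0\}$. Its limit set is invariant and lies in $\{q=0\}$, so it is $p_2$.

Next, we bound $y$. Set $\Phi(y)=\int_0^y\frac{w\,dw}{1-\delta w}$. Then $(k^2+\Phi(y))'=-2Hk^2$ by \eqref{e:sys}. Since $1-\delta\beta\geq\frac19$ and $\Phi(y)\geq\int_0^{|y|}\frac{w\,dw}{1+w}$, there is an absolute constant $C$ so that $|y|\leq C$ as long as $H\geq0$.

Fix a small closed ball $\Omega$ about $p_2$ in which $u_1\geq\frac12$, $h>0$ and $|\rho|\leq1$. By the first step, there are $s_j$ with $z_j(s_j)\to p_2$ and $\sup_{s\leq s_j}\rho_j\to0$. Since $\dot\rho_j\geq\rho_j>0$ in $\Omega$, the orbit $z_j$ reaches $\partial\Omega$ at a first time $s_j'>s_j$, and $s_j'-s_j\to\infty$. For $s\leq s_j'$, we have $\rho_j\leq1$. Since $H$ is decreasing, we also have $H>0$ there, and hence $|\omega_j|\leq C\rho_j$.

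A subsequence of $z_j(s_j'+\cdot\,)$ converges to a nonconstant orbit that stays in $\Omega$ for $s\leq0$. This orbit comes from $p_2$, so it lies in the invariant subspace $\{x=\frac15,\,u_1=u_2\}$. It has $|\omega|\leq C\rho$, so the $\rho$-component of its $\xi$ is positive. It therefore defines a solution in the variable $t$, with the stated behavior as $t\to0$. Let $t_0$ correspond to $s=0$, and translate the $j$-th solution so that $t_0$ corresponds to $s_j'$. The lemma follows from continuous dependence.
\end{proof}

The expanders are the orbits from $p_3$ with $\xi=(c_0^{-2},1,\beta)$. As above, $b$ is odd in $t$ with $b'(0)=1$, while $c$ and $y$ are even, so the metric and $f$ are smooth at the zero section. Equation \eqref{e:econ} holds because $v^2\,(H^2-Q-R_0-y-6)$ is constant and $O(t^4)$. After translating $s$, we have $\xi=(1,c_0^2,c_0^2\beta)$, which tends to $(1,0,0)$ as $c_0\to0$, uniformly for bounded $\beta$. Substituting in \eqref{e:vf} shows that the limiting orbit is
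\begin{align}
\kappa=\rho=\omega=0\,,\qquad u_1=1-2x\,,\qquad u_2=3x\,,\qquad\dot x=2x\,(1-5x)\,.\notag
\end{align}
This is the Bryant--Salamon metric. Along it, $x\to\frac15$ and $c^2P^2=(u_1-u_2)^2/x=(1-5x)^2/x$.

\subsection{Conical ends}

\begin{Lem}\label{l:cone}
Let $dt^2+g_{b,c}$ be a shrinker ($\lambda=1$) or an expander ($\lambda=-1$). Suppose that $H/t\to-\lambda$ and $L_i=O(t^{-1})$, and that $b/t$ and $c/t$ have positive limits $b_\infty$ and $c_\infty$. Then the metric is asymptotic to $C_{b_\infty,c_\infty}$. In particular, $t^2R$ converges to the value of $\cR$ on this cone.
\end{Lem}

\begin{proof}
The functions $e_i=L_i'+L_i^2$ equal $b''/b$ and $c''/c$. They are bounded since $L_i'+HL_i=r_i-\lambda$. Differentiating this equation and using $H'=-\lambda-Q$ gives
\begin{align}\label{e:ei}
e_i'+(H-L_i)\,e_i=r_i'+L_i\,(Q+r_i-L_i^2)=O(t^{-3})\,.
\end{align}
Integrate forward if $\lambda=-1$, and backward from infinity if $\lambda=1$, to get $e_i=O(t^{-4})$.

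Suppose inductively that $e_i^{(j)}=O(t^{-4-j})$ for $j<m$. Then $e_i^{(m)}$ grows at most polynomially. Differentiating \eqref{e:ei} $m$ times shows that it satisfies the same equation with right side $O(t^{-3-m})$. Hence $e_i^{(m)}=O(t^{-4-m})$. It follows that $\epsilon\,b(r/\epsilon)\to b_\infty r$ and $\epsilon\,c(r/\epsilon)\to c_\infty r$, smoothly on compact subsets of $\{r>0\}$. The rescaled sets $\{t\leq r/\epsilon\}$ have diameter at most $2r+O(\epsilon)$, which gives the Gromov--Hausdorff convergence.
\end{proof}

\end{document}
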